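\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\setlist[enumerate,1]{leftmargin=*,label={\textnormal{(\roman*)}},topsep=0.5ex}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\hi}{\mathrm{high}}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\ieps}{\frac{1}{\eps}}

\title{Makespan Scheduling in Single-Exponential Time:\\
Sequential versus Monotone Moldable Jobs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
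A moldable job may run on any number of processors, and it is monotone if extra processors never reduce its work. Sequential jobs, which gain nothing from extra processors, are the simplest special case. We ask how fast the makespan can be approximated within a factor $1+\eps$ in these two settings.

For sequential jobs, i.e.\ for the classical problem $P\|C_{\max}$, we give a deterministic approximation scheme with running time $2^{O(1/\eps)}+O(n)$. The best previous bound was $2^{O(\ieps\log\ieps)}+O(n)$. It is known that the exponent cannot be lowered to $(1/\eps)^{1-\delta}$ for any $\delta>0$ under the Exponential Time Hypothesis.

For monotone moldable jobs we prove that the logarithm cannot be removed. Under the same hypothesis, no scheme runs in time $2^{o(\ieps\log\ieps)}$ times a polynomial in the input length. Hence monotone moldable jobs are strictly harder to schedule almost optimally than sequential jobs.
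\end{abstract}

\section{Introduction}

We are given a set $J$ of $n$ jobs and $m$ identical processors, also called machines. A \emph{moldable} job $j$ takes time $t_j(k)$ on $k$ processors. A schedule chooses for every job a starting time and a set of processors, which the job occupies without interruption. No processor may run two jobs at once. We want to minimize the \emph{makespan}, the time at which all jobs are done, and we write $\OPT$ for its minimum.

A job is \emph{monotone} if $t_j(k)$ is non-increasing and the work $k\,t_j(k)$ is non-decreasing in $k$. It is \emph{sequential} if $t_j(k)=p_j$ for all $k$. Sequential jobs are monotone, and scheduling them is the problem $P\|C_{\max}$.

An approximation scheme computes a schedule of makespan at most $(1+\eps)\OPT$ for any given $\eps>0$. It is an EPTAS if its running time is $f(\eps)$ times a fixed polynomial in the input length $\|I\|$. Both problems are strongly NP-hard, so $f$ cannot be a polynomial unless $\mathrm{P}=\mathrm{NP}$. Our subject is the growth of $f$. Lower bounds rest on the Exponential Time Hypothesis (ETH), which says that 3-SAT with $N$ variables cannot be decided in time $2^{o(N)}$. Running times count arithmetic operations, including rounding to an integer. Logarithms are binary.

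\paragraph*{Previous Results}

Mouni\'e, Rapine, and Trystram~\cite{MRT} gave a $(\frac32+\eps)$-approximate algorithm for monotone jobs. Jansen and Land~\cite{JL} made its running time linear in $n$ and polylogarithmic in $m$. They also found an FPTAS for $m\ge 8n/\eps$, which they combined with the scheme of Jansen and Th\"ole~\cite{JT} into a PTAS. They closed by asking whether guarantees below $\frac32$ can be reached efficiently, for instance by an EPTAS. Fast algorithms with guarantees of about $1.46$~\cite{JO} and $1.44$~\cite{EJO} have been found since.

Any such EPTAS must in particular handle sequential jobs. For these, Hochbaum and Shmoys~\cite{HS} gave a PTAS, and Alon, Azar, Woeginger, and Yadid~\cite{AAWY} gave an EPTAS with doubly exponential $f$. Table~\ref{tbl:times} lists the later improvements. The most recent one~\cite{J26} also covers uniformly related machines.

\begin{table}[ht]
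\caption{Approximation schemes for $P\|C_{\max}$ with $f(\eps)=2^{O(E)}$.}
\label{tbl:times}
\centering
\begin{tabular}{ll}
\toprule
Algorithm & $E$\\
\midrule
Jansen~\cite{J10} & $\eps^{-2}\log^3(1/\eps)$\\
Jansen, Klein, and Verschae~\cite{JKV} & $\eps^{-1}\log^4(1/\eps)$\\
Jansen and Rohwedder~\cite{JR} & $\eps^{-1}\log^2(1/\eps)$\\
Berndt, Deppert, Jansen, and Rohwedder~\cite{BDJR} & $\eps^{-1}\log(1/\eps)\log\log(1/\eps)$\\
Jansen~\cite{J26} & $\eps^{-1}\log(1/\eps)$\\
Section~\ref{sec:scheme} & $\eps^{-1}$\\
\bottomrule
\end{tabular}
\end{table}

Chen, Jansen, and Zhang~\cite{CJZ} showed that ETH excludes a running time of $2^{O((1/\eps)^{1-\delta})}+n^{O(1)}$ for every $\delta>0$. We know of no stronger bound for monotone moldable jobs. So it was conceivable that both problems require the same dependence on~$\eps$.

\paragraph*{Our Contribution}

We show that they do not. Section~\ref{sec:lower} contains a lower bound for moldable jobs.

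\begin{theorem}\label{thm:lower}
Unless ETH fails, there is no approximation scheme for scheduling monotone moldable jobs with running time $2^{o(\ieps\log\ieps)}\cdot\|I\|^{O(1)}$. This holds even if all values $t_j(k)$ are listed in the input, and whether or not jobs must use consecutive processors.
\end{theorem}

In Section~\ref{sec:scheme} we prove our main result, a scheme for sequential jobs that is faster than this.

\begin{theorem}\label{thm:scheme}
There is a deterministic approximation scheme for $P\|C_{\max}$ with running time $2^{O(1/\eps)}+O(n)$.
\end{theorem}

The logarithm in the earlier bounds has a simple cause. Rounding to relative accuracy $\eps$ leaves $\Theta(\ieps\log\ieps)$ job sizes, and the integer programs have a constraint for each size. Our algorithm does not enforce these constraints. It divides the sizes into $1/\eps$ buckets and only requires the right \emph{number} of jobs in each bucket. Within a bucket, the sizes it plans with must approximately dominate the true sizes in the sense of majorization. This condition is a system of linear inequalities. A dynamic program that repeatedly halves the set of machines needs to check each inequality at only one depth of the recursion, and it can forget the inequality above that depth. As a result, a state has only $O(1/\eps)$ bits.

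We build on two earlier ideas. Halving a solution with the help of discrepancy bounds is due to Jansen and Rohwedder~\cite{JR}. Fixing the number of jobs per bucket on each machine, and then balancing the loads by swaps, is due to Buchem, Rohwedder, Vredeveld, and Wiese~\cite{BRVW}. The sparse test for majorization and its distribution over the depths of the recursion are new. In the lower bound we pack logarithmically many Boolean constraints into one equation, in the spirit of Knop, Pilipczuk, and Wrochna~\cite{KPW}, and we route along a three-stage network as in Clos~\cite{Clos}.

\section{A Lower Bound for Monotone Moldable Jobs}\label{sec:lower}

This section is devoted to Theorem~\ref{thm:lower}. We reduce from \textsc{Positive 1-in-3-SAT}: given $N$ clauses of three unnegated variables each, decide whether some assignment makes exactly one variable per clause true. The standard reduction from 3-SAT~\cite{Schaefer} has linear size. By the sparsification lemma~\cite{IPZ}, ETH therefore excludes a running time of $2^{o(N)}$. We assume that $N$ is larger than a suitable constant.

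The processors will form $\Theta(1/\eps)$ groups, and the capacity of a group will encode up to $\Theta(\log\ieps)$ constraints. The obstacle is \emph{compression}~\cite{JL}: a monotone job on $w$ processors can give up one of them and is slowed down only by a factor $1+O(1/w)$. So we must keep all allotments well below $1/\eps$, although we have to connect $\Theta(1/\eps)$ groups in an arbitrary pattern. We do this by giving the groups a product structure.

\subsection{Distributing the Formula}

Let $u$ be a multiple of $16$, and put $P=2^u$ and $M=P^2/2$. Define
\[
A=\{16^j p : 0\le j<u/16,\ p\text{ prime},\ P<p<2P\},\qquad K=\{P/2,\dots,P-1\}.
\]
The elements of $S=A\times K$ are called \emph{sites}, and $A\times\{k\}$ is \emph{column} $k$. By Chebyshev's estimates there are $\Theta(P/u)$ primes between $P$ and $2P$. Thus $|A|=\Theta(P)$ and $|S|=\Theta(M)$. We choose the least $u$ with $N\le u|S|/2000$. Then
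\begin{equation}\label{eq:size}
N=\Theta(M\log M).
\end{equation}

\begin{lemma}\label{lem:system}
In polynomial time we can construct a system of equations over $\{0,1\}$, and place each of its variables at a site, such that the following holds.
\begin{enumerate}
\item The system is solvable if and only if the formula is a yes-instance.
\item Each equation requires that two or three distinct variables sum to $1$. It is either \emph{local}, with all variables at one site, or a \emph{wire}, with two variables whose sites differ in exactly one coordinate.
\item Each variable occurs in one, two or three equations, and each site is involved in at most $u/16$ equations.
\end{enumerate}
\end{lemma}

\begin{proof}
Distribute the clauses so that each site receives at most $\nu=\lceil N/|S|\rceil$ of them. For each clause create three new variables at its site, one per occurrence, and require that they sum to $1$. It remains to force consecutive occurrences $z,z'$ of the same original variable to be equal. Let $(a,k)$ and $(a',k')$ be their sites. For some $a''\in A$ we create variables $z_1$ at $(a'',k)$, $z_2$ at $(a'',k')$ and $z_3$ at $(a',k')$, with the equations
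\[
z+z_1=1,\qquad z_1+z_2=1,\qquad z_2+z_3=1,\qquad z_3+z'=1 .
\]
This gives (i), (ii), and the first part of (iii).

We choose $a''$ greedily. A column contains at most $3\nu|A|$ occurrences, and each belongs to at most two pairs. So a column receives at most $6\nu|A|$ variables of the kinds $z_1$ and $z_2$. At any time, at most $|A|/3$ of its sites hold $18\nu$ or more of them. Hence we can choose $a''$ such that $(a'',k)$ and $(a'',k')$ both hold fewer. In the end a site holds at most $3\nu+3\nu+20\nu$ variables. It is involved in at most $78\nu\le 78(u/2000+1)\le u/16$ equations.
\end{proof}

For a site $s=(a,k)$ let $\varphi(s)=ak$.

\begin{lemma}\label{lem:mult}
In polynomial time we can find a positive integer $\mu(e,s)\le M/12$ for each equation $e$ and each site $s$ involved in $e$, such that the following holds.
\begin{enumerate}
\item If $e$ is a wire between $s$ and $s'$, then $\mu(e,s)\varphi(s)=\mu(e,s')\varphi(s')$.
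\item For each site $s$, if $\sum_e c_e\,\mu(e,s)=0$ with all $c_e\in\{-2,\dots,2\}$, then all $c_e$ are zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose a positive integer $d_e$ for each equation. If $e$ is local, we set $\mu(e,s)=d_e$. If $e$ is a wire between $s$ and $s'$, we let $\mu(e,s)$ be $d_e$ times that coordinate of $s'$ in which it differs from $s$, and symmetrically for $\mu(e,s')$. This gives~(i).

Choose the numbers $d_e$ one after another, maintaining (ii). At each of the at most two sites of $e$, the earlier equations exclude at most $2\cdot5^{u/16}$ values of $d_e$. So we find $d_e\le4\cdot 5^{u/16}+1=O(P^{0.15})$. All coordinates are at most $2P^{1.25}$. Hence $\mu(e,s)=O(P^{1.4})$, which is at most $M/12$ for large $N$.
\end{proof}

\subsection{The Scheduling Instance}

For each site $s$ we introduce two \emph{groups}. The group $\lo(s)$ has \emph{weight} $\varphi(s)$, and the group $\hi(s)$ has weight $4\varphi(s)$. Let $r_e$ be the number of variables in equation $e$. The \emph{capacities} of the groups are
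\[
c(\hi(s))=\sum_e\mu(e,s),\qquad c(\lo(s))=4\sum_e(r_e-1)\mu(e,s),
\]
where the sums range over the equations involving $s$. The number $m$ of processors is the sum of all capacities.

Every weight has the form $4^i x$ with $x=pk\in[M,4M)$. The weight determines $i$ and $x$, and $x$ determines $p$ and $k$ because $p>P>k$. So all weights are distinct. Moreover, two distinct numbers of the form $4^ix$ with an integer $x\in[M,4M)$ differ by a factor of at least $1+\frac1{4M}$. If we number the $R=2|S|$ groups by increasing weight $\varphi_1<\dots<\varphi_R$, we obtain
\begin{equation}\label{eq:growth}
\varphi_\sigma\ge\Bigl(1+\frac{\sigma-\rho}{4M}\Bigr)\varphi_\rho\qquad\text{for }\sigma\ge\rho .
\end{equation}
Put $H=\max(8M,R)$, $h_\rho=H+\rho$, and $T=5H$. For each group $\rho$ we create $c(\rho)$ \emph{fillers}. These are sequential jobs with processing time $T-h_\rho$.

The other jobs are called \emph{switches}. A switch has two \emph{options}, each a pair $(\rho,w)$ of a group and a width.
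\begin{itemize}
\item For a variable $z$ at site $s$, let $w_z=\sum_{e\ni z}\mu(e,s)$. We create a switch with the options $(\hi(s),w_z)$ and $(\lo(s),4w_z)$.
\item For a wire $e$ between $s$ and $s'$, we create two switches. The \emph{high} one has the options $(\hi(s),\mu(e,s))$ and $(\hi(s'),\mu(e,s'))$. The \emph{low} one has the options $(\lo(s),4\mu(e,s))$ and $(\lo(s'),4\mu(e,s'))$.
\end{itemize}
All widths are at most $M$. The processing time of a switch $j$ is
\begin{equation}\label{eq:time}
t_j(k)=\min_{\text{options }(\rho,w)}\ h_\rho\cdot\max(1,w/k).
\end{equation}
Each of the two terms is monotone in time and in work, and so is their minimum. The instance, including the tables of all $t_j(k)$, can be written down in time polynomial in $N$.

The product $w\varphi_\rho$ is the same for both options of a switch $j$. We call it the \emph{value} $V_j$. We have
\begin{equation}\label{eq:balance}
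\sum_j V_j=\sum_\rho c(\rho)\varphi_\rho ,
\end{equation}
because a local equation $e$ at $s$ contributes $4r_e\mu(e,s)\varphi(s)$ to both sides, and a wire $e$ at $s$ and $s'$ contributes $16\mu(e,s)\varphi(s)$ to both sides.

\subsection{Analysis}

\begin{lemma}\label{lem:yes}
If the system is solvable, there is a schedule of makespan $T$ in which every job uses consecutive processors.
\end{lemma}

\begin{proof}
Send the switch of a variable to its high group if the variable is $1$, and to its low group otherwise. Consider a wire whose variable at $s$ is $1$ and whose variable at $s'$ is $0$. Send its high switch to $\hi(s')$ and its low switch to $\lo(s)$.

Now each equation $e$ involving a site $s$ accounts for width $\mu(e,s)$ in $\hi(s)$ and for width $4(r_e-1)\mu(e,s)$ in $\lo(s)$. So each group $\rho$ receives total width exactly $c(\rho)$. Reserve $c(\rho)$ consecutive processors for it. Run its switches side by side during $[0,h_\rho]$, and its fillers afterwards.
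\end{proof}

\begin{lemma}\label{lem:no}
If there is a schedule of makespan less than $T+1$, the system is solvable.
\end{lemma}

\begin{proof}
A filler takes time at least $3H$, and a switch takes time at least $H+1$. So no two of the $m$ fillers share a processor, and every processor runs exactly one filler. We count a processor as a member of the group of its filler and give it the weight of that group. A processor of group $\sigma$ runs at most one switch, and this switch takes time less than $h_\sigma+1$.

Consider a switch $j$ on $k$ processors, and let $(\rho,w)$ be an option that attains the minimum in~\eqref{eq:time}. Let $\sigma$ be the group of any processor used by $j$. We compare the total weight of the processors of $j$ with $V_j$.

If $k\ge w$, then $h_\rho<h_\sigma+1$, so $\sigma\ge\rho$. The total weight is at least $w\varphi_\rho=V_j$. Equality holds only if $j$ uses exactly $w$ processors, all from group $\rho$.

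If $k<w$, put $x=w/k\ge1+1/M$. From $xh_\rho<h_\sigma+1$ we get
\[
\sigma-\rho>(x-1)H-1\ge(x-1)\,4M .
\]
By~\eqref{eq:growth} we have $\varphi_\sigma>x\varphi_\rho$. The total weight thus exceeds $kx\varphi_\rho=V_j$.

Different switches use disjoint sets of processors. By~\eqref{eq:balance}, every switch therefore runs exactly as one of its options prescribes, and every processor runs a switch. Set a variable to $1$ if its switch runs in the high group, and to $0$ otherwise. Let $y(e,s)=1$ if $e$ is a wire whose high switch runs in $\hi(s)$, and $y(e,s)=0$ otherwise. Since $\hi(s)$ is filled exactly,
\[
\sum_e\mu(e,s)\Bigl(y(e,s)+\sum_{z\in e\text{ at }s}z-1\Bigr)=0 .
\]
The terms in parentheses lie in $\{-1,0,1,2\}$, so they all vanish by Lemma~\ref{lem:mult}. Hence the local equations are satisfied. For a wire $e$ with $z$ at $s$ and $z'$ at $s'$, we get $z+z'=2-y(e,s)-y(e,s')=1$.
\end{proof}

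\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Run the scheme with $\eps=1/(2T)$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, it returns a makespan below $T+1$ if and only if the formula is a yes-instance. We have $1/\eps=\Theta(M)$. By~\eqref{eq:size}, the assumed running time is $2^{o(M\log M)}N^{O(1)}=2^{o(N)}$.
\end{proof}

\section{A Single-Exponential Scheme for Sequential Jobs}\label{sec:scheme}

We turn to Theorem~\ref{thm:scheme}. We may assume that $m\le n$ and that $\eps=2^{-r}$ for an integer $r\ge3$. Put $B=1/\eps$. We will find a schedule of makespan at most $(1+23\eps)\OPT$; the theorem follows by rescaling $\eps$.

Scale the processing times, which we call \emph{sizes}, so that $\max(\max_jp_j,\frac1m\sum_jp_j)=1$. Then $1\le\OPT\le2$. Jobs of size at most $\eps$ are \emph{small}. We put them aside until Section~\ref{sec:together}.

\subsection{Rounding}

For $0\le k<r$, the sizes in $(2^{-k-1},2^{-k}]$ form \emph{scale} $k$. Whenever a scale is fixed, we write $q=2^k$. We round every size of scale $k$ up to a multiple of $\eps/q$, which increases it by a factor of at most $1+2\eps$. The possible rounded sizes are called \emph{classes}. Each scale has $B/2$ classes.

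For $1\le b<B$, \emph{bucket} $b$ consists of the classes in $(b\eps,(b+1)\eps]$. Each bucket lies in one scale, and scale $k$ has $B/(2q)$ buckets. The classes of bucket $b$ are $b\eps+f\eps/q$ for $f\in\{1,\dots,q\}$. We call $f$ the \emph{offset} of the class.

Fix a target $T\le3$. A \emph{configuration} is a possibly empty multiset of classes with total size at most $T$. Its elements are called \emph{slots}. A \emph{plan} is a list of configurations, one per machine. A slot of scale $k$ is larger than $1/(2q)$, so every configuration $C$ satisfies
\begin{equation}\label{eq:weight}
\sum_{\text{slots of }C}\frac1q\le6 .
\end{equation}

We will use twice that the number of multisets with at most $R$ elements from a set of size $D$ is
\begin{equation}\label{eq:multiset}
\binom{R+D}{D}=\sum_i\binom Ri\binom Di\le\sum_i\frac{(RD)^i}{(i!)^2}\le \exp\bigl(2\sqrt{RD}\bigr).
\end{equation}

\begin{lemma}\label{lem:configs}
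The number of multisets of classes with total size at most $6$ is $2^{O(B)}$.
\end{lemma}

\begin{proof}
Such a multiset has at most $12q$ elements of scale $k$. By~\eqref{eq:multiset} there are $\exp(O(\sqrt{qB}))$ ways to choose them. Finally, $\sum_{k<r}\sqrt{2^kB}=O(B)$.
\end{proof}

\subsection{Replacing Slots by Jobs}

The slots of our plan will not have the same sizes as the jobs. We now describe a weaker condition that is sufficient.

For a plan $X$ and a bucket $b$, let $n_b(X)$ be the number of slots in bucket $b$. For an integer $x$ let
\[
\Phi_b(X,x)=\sum_{\text{slots in bucket }b}\max(0,\,x-f),
\]
where $f$ is the offset of the slot. We write $n_b$ and $\Phi_b(x)$ for the same quantities formed with the rounded jobs. Let $N_b(x)$ be the number of jobs in bucket $b$ with offset at most $x$. The functions $\Phi_b(X,\cdot)$ and $\Phi_b$ are convex, and
\begin{equation}\label{eq:slope}
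\Phi_b(x+1)-\Phi_b(x)=N_b(x).
\end{equation}

\begin{definition}
A plan $X$ is \emph{usable} if it consists of $m$ configurations and satisfies $n_b(X)=n_b$ and $\Phi_b(X,x)\le\Phi_b(x+3)$ for all buckets $b$ and all integers $x$.
\end{definition}

The \emph{type} of a configuration, or of a machine, is the vector that gives its number of slots, or jobs, in each bucket. Suppose that every machine has a prescribed type, and that the types add up to the numbers of jobs in the buckets. For a set $R$ of machines, let $\Lambda(R)$ be the least total size of jobs that can fill the machines of $R$ according to their types. It is attained by taking the smallest jobs of each bucket.

\begin{lemma}\label{lem:usable}
The types of a usable plan satisfy $\Lambda(R)\le|R|\,(T+18\eps)$ for every set $R$ of machines.
\end{lemma}

\begin{proof}
Fix a bucket $b$ and $0\le t\le n_b$. Let $F_t$ be the sum of the $t$ smallest offsets of jobs in the bucket. We have $\Phi_b(x)\ge tx-F_t$ for all $x$. Equality holds if $x$ is the $t$-th smallest offset, or if $t=x=0$. Hence $F_t=\max_x(tx-\Phi_b(x))$. The same formula holds for the sum $F'_t$ of the $t$ smallest offsets of slots. Therefore
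\[
F_t=\max_x\bigl(t(x+3)-\Phi_b(x+3)\bigr)\le3t+\max_x\bigl(tx-\Phi_b(X,x)\bigr)=3t+F'_t .
\]
So the $t$ smallest jobs exceed any $t$ slots of the bucket by at most $3t\eps/q$ in total size. Apply this in every bucket to the slots of $R$, and use~\eqref{eq:weight}.
\end{proof}

The next lemma is essentially the local search of Buchem et al.~\cite{BRVW}. We include a proof in the style of push--relabel algorithms.

\begin{lemma}\label{lem:swap}
Suppose that $\Lambda(R)\le|R|\,U$ for every set $R$ of machines. Then the jobs can be assigned according to the prescribed types so that every load is at most $U+\eps$. This takes time polynomial in $B$ and in the numbers of jobs and machines.
\end{lemma}

\begin{proof}
Start with any assignment that respects the types. Draw an arc $i\to i'$ between distinct machines if some job on $i$ is strictly larger than a job of the same bucket on $i'$. No arc leaves the set $R$ of machines reachable from a given machine. So $R$ holds the smallest jobs of each bucket, and its total load is $\Lambda(R)$. Hence every machine can reach a machine of load at most $U$.

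We maintain integer labels $d(i)$, initially zero, with two invariants:
\begin{enumerate}
\item $d(i')\ge d(i)-1$ for every arc $i\to i'$, and
\item every machine with a positive label has load greater than $U$.
\end{enumerate}
While some machine $i$ has load greater than $U+\eps$, we do the following. If there is an arc $i\to i'$ with $d(i')=d(i)-1$, we swap two jobs that witness this arc. Otherwise we increase $d(i)$ by one.

A swap moves less than $\eps$ load, so (ii) is preserved. Increasing a label preserves (i). Now let job $a$ on $i$ be swapped with the smaller job $a'$ on $i'$. Arcs between $i$ and $i'$ satisfy (i). Let $c$ be a job of the same bucket on a third machine $i''$. There are four ways in which it can witness an arc together with $a$ or $a'$ after the swap.
\begin{itemize}
\item If $c>a$, the arc $i''\to i'$ existed before, since $c>a'$.
\item If $a'>c$, the arc $i\to i''$ existed before, since $a>c$.
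\item If $a>c$, we get $i'\to i''$. The earlier arc $i\to i''$ shows $d(i'')\ge d(i)-1=d(i')$.
\item If $c>a'$, we get $i''\to i$. The earlier arc $i''\to i'$ shows $d(i)>d(i')\ge d(i'')-1$.
\end{itemize}
So (i) is preserved as well.

Every machine reaches a machine with label zero, so all labels stay below the number of machines. This bounds the number of label increases. Consider the non-negative sum $\sum_i d(i)\cdot\mathrm{load}(i)$. A label increase raises it by at most the number of jobs. A swap lowers it by at least $\eps^2$, as all classes are multiples of $\eps^2$. So the number of swaps is polynomial too.
\end{proof}

\subsection{Reducing the Number of Constraints}

It remains to find a usable plan. We first show that the inequalities for $\Phi_b$ need to be checked at few points only.

Fix a bucket $b$ and let $s=\lceil\sqrt q\,\rceil$. Its \emph{breakpoints} are $1=x_0<x_1<\dots$, ending with $q$. Here $x_{i+1}$ is the least integer $x>x_i$ for which
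\begin{equation}\label{eq:rules}
x=q,\qquad\text{or}\qquad x=x_i+s,\qquad\text{or}\qquad N_b(x)>\Bigl(1+\frac1s\Bigr)N_b(x_i).
\end{equation}

\begin{lemma}\label{lem:break}
Suppose that $n_b(X)=n_b$, and that every breakpoint $x$ satisfies
\begin{equation}\label{eq:check}
\Phi_b(X,x)\le\Phi_b(x)+N_b(x-1).
\end{equation}
Then $\Phi_b(X,x)\le\Phi_b(x+3)$ for all integers $x$.
\end{lemma}

\begin{proof}
By~\eqref{eq:slope} it suffices to prove $\Phi_b(X,x)\le\Phi_b(x)+3N_b(x)$. For $x\le1$ the left side is zero. For $x\ge q$, both $\Phi_b(X,\cdot)$ and $\Phi_b$ are linear with slope $n_b$, so the claim follows from~\eqref{eq:check} at $q$.

Now let $x_i\le x\le x_{i+1}$, and put $N=N_b(x_i)$. On this interval, which has length at most $s$, the slopes of $\Phi_b$ lie between $N$ and $(1+1/s)N$. So the chord of $\Phi_b$ over the interval exceeds $\Phi_b$ by at most $N$. At both endpoints, $\Phi_b(X,\cdot)$ exceeds $\Phi_b$ by at most $2N$, by~\eqref{eq:check}. Since $\Phi_b(X,\cdot)$ is convex, we get $\Phi_b(X,x)\le\Phi_b(x)+3N\le\Phi_b(x)+3N_b(x)$.
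\end{proof}

In total there may still be too many breakpoints, so we spread them over the \emph{levels} $\ell=0,\dots,\lambda$, where $\lambda=\lceil\log m\rceil$. At level $\ell$ we will look at plans for about $m/2^\ell$ machines. Let $\kappa=160$, and for each scale let $Q=2\kappa q^3$.

\begin{definition}
The class with offset $f$ in bucket $b$ is \emph{rare} at level $\ell$ if $N_b(f)\le2^\ell$. A breakpoint $x$ of bucket $b$ is \emph{active} at level $\ell$ if $2^\ell<N_b(x-1)\le2^\ell Q$.

The \emph{$\ell$-signature} of a plan $X$ consists of
\begin{enumerate}
\item the number of its configurations,
\item the number $n_b(X)$ for each bucket $b$,
\item the number of its slots in each rare class, and
\item the value $\Phi_b(X,x)$ for each active breakpoint $x$ of each bucket $b$.
\end{enumerate}
The signature is \emph{admissible} if, respectively,
\begin{enumerate}
\item the number of configurations differs from $m/2^\ell$ by at most $\kappa$,
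\item $|n_b(X)-n_b/2^\ell|\le\kappa q^2$ for each bucket,
\item in each scale, at most $B/q+\kappa q$ slots belong to rare classes, and
\item $\Phi_b(X,x)\le\Phi_b(x)/2^\ell+\kappa q^3$ for each active breakpoint.
\end{enumerate}
\end{definition}

If $N_b(x-1)\le2^\ell$, then all offsets below $x$ are rare, and $\Phi_b(X,x)$ can be computed from part (iii). Thus the $\ell$-signature determines $\Phi_b(X,x)$ for every breakpoint with $N_b(x-1)\le2^\ell Q$. Also, a class that is rare at level $\ell$ is rare at level $\ell+1$. All entries of a signature are additive. It follows that \emph{the $(\ell+1)$-signatures of two plans determine the $\ell$-signature of their union.}

\begin{lemma}\label{lem:count}
At each level there are $2^{O(B)}$ admissible signatures.
\end{lemma}

\begin{proof}
Part (i) has $O(1)$ possible values. We count the bits needed for the other parts in scale $k$.

The active breakpoints of a bucket are consecutive. Consider the steps from one of them to the next, except for the last such step. During these steps, $N_b$ stays in $(2^\ell,2^\ell Q]$. Since $(1+1/s)^s\ge2$, at most $s\log Q$ of them are caused by the third rule in~\eqref{eq:rules}. At most $q/s\le s$ are caused by the second rule, and none by the first. So a bucket has $O(\sqrt q\,(k+1))$ active breakpoints.

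For an active breakpoint we have $\Phi_b(x)\le qN_b(x-1)\le q2^\ell Q$. An admissible $\Phi_b(X,x)$ is therefore a non-negative integer of size $O(q^4)$. Likewise, $n_b(X)$ has $O(q^2)$ admissible values. As there are $B/(2q)$ buckets, parts (ii) and (iv) need $O\bigl((k+1)^2B/\sqrt q\bigr)$ bits.

Part (iii) is a multiset of at most $B/q+\kappa q$ elements from $B/2$ classes. By~\eqref{eq:multiset} it needs $O(B/\sqrt q+\sqrt{qB})$ bits. Summing over the scales gives
\[
O\Bigl(\sum_{k<r}\frac{(k+1)^2B}{2^{k/2}}+\sum_{k<r}2^{k/2}\sqrt B\Bigr)=O(B).\qedhere
\]
\end{proof}

\subsection{Halving a Schedule}

We show next that a schedule can be assembled from parts with admissible signatures. We use the theorem of Beck and Fiala~\cite{BF}: for any real vectors $v_i$ with $\|v_i\|_1\le t$ there are signs such that $\|\sum_i\pm v_i\|_\infty\le2t$. In other words, the vectors can be split into two sets whose sums differ from half of the total by at most $t$ in every coordinate.

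\begin{lemma}\label{lem:tree}
Suppose that the rounded jobs have a schedule of makespan at most $T$, and regard it as a plan. Then there is a complete binary tree of depth $\lambda$ whose nodes are plans, such that the root is this plan, each inner node is the union of its two children, and each node at depth $\ell$ has an admissible $\ell$-signature.
\end{lemma}

\begin{proof}
For each machine $i$ and level $\ell$ we define a vector $v_i^\ell$. It has one coordinate equal to $1$. For each class, it has a coordinate equal to the number of jobs of this class on $i$, divided by $q$. For each scale, it has a coordinate equal to the number of jobs on $i$ in classes of this scale that are rare at level $\ell$, divided by $q$. By~\eqref{eq:weight} we have $\|v_i^\ell\|_1\le13$.

To split a node at depth $j$, we apply the Beck--Fiala theorem to the concatenated vectors
\[
\bigl(2^{-(\ell-j)/2}\,v_i^\ell\bigr)_{j<\ell\le\lambda}
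\]
of its machines. Their norm is at most $13\gamma$, where $\gamma=\sum_{t\ge1}2^{-t/2}=1+\sqrt2$. So in each child, the sum of the vectors $v_i^\ell$ differs from half of the sum in the parent by at most $13\gamma\,2^{(\ell-j)/2}$ per coordinate. Each later split halves this error. In a node at depth $\ell$, the sum of the $v_i^\ell$ therefore differs from $2^{-\ell}$ times the sum over all machines by at most
\[
\sum_{j<\ell}13\gamma\,2^{(\ell-j)/2}\,2^{-(\ell-j-1)}\le26\gamma^2<\kappa
\]
per coordinate.

This gives condition (i). The number of jobs of any class is within $\kappa q$ of $2^{-\ell}$ times its total. A bucket has $q$ classes, and each job contributes at most $q$ to $\Phi_b$ at a breakpoint. This gives (ii) and (iv). Finally, each of the $B/(2q)$ buckets of a scale has at most $2^\ell$ jobs in rare classes, which gives (iii).
\end{proof}

Algorithm~\ref{alg:plan} builds such trees from the leaves upwards and keeps only one plan per signature. Let $\sigma^*$ be the $0$-signature whose first entry is $m$ and whose other entries are computed from the rounded jobs.

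\begin{algorithm}[ht]
\For{each plan $X$ with at most $\kappa+1$ configurations}{
  \If{the $\lambda$-signature of $X$ is admissible and not yet in table $D_\lambda$}{store $X$ in $D_\lambda$\;}
}
\For{$\ell=\lambda-1,\dots,0$}{
  \For{all $X',X''$ in $D_{\ell+1}$, not necessarily distinct}{
    $X\leftarrow$ the union of $X'$ and $X''$, with multiplicities\;
    \If{the $\ell$-signature of $X$ is admissible and not yet in $D_\ell$}{store $X$ in $D_\ell$\;}
  }
}
\lIf{$D_0$ contains a plan with signature $\sigma^*$}{\Return{this plan}}
\lElse{reject $T$}
\caption{Finding a usable plan for the target $T$}
\label{alg:plan}
\end{algorithm}

\begin{lemma}\label{lem:dp}
Algorithm~\ref{alg:plan} runs in time $2^{O(B)}(\lambda+1)$. It does not reject if the rounded jobs have a schedule of makespan at most $T$. Every plan it returns is usable.
\end{lemma}

\begin{proof}
We store a plan by listing the multiplicity of each configuration. The running time then follows from Lemmas~\ref{lem:configs} and~\ref{lem:count}.

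Suppose that a schedule exists, and take the tree from Lemma~\ref{lem:tree}. A leaf has at most $m/2^\lambda+\kappa\le\kappa+1$ configurations, so its signature appears in $D_\lambda$. The signatures of two children determine the signature of their parent. By induction, the signature of every node at depth $\ell$ appears in $D_\ell$. The root has signature $\sigma^*$.

Now let $X$ be a returned plan. It has $m$ configurations, and $n_b(X)=n_b$ for all $b$. By Lemma~\ref{lem:break} it remains to verify~\eqref{eq:check} for each breakpoint $x$ of each bucket $b$. If $N_b(x-1)\le Q$, the $0$-signature determines $\Phi_b(X,x)$, and so $\Phi_b(X,x)=\Phi_b(x)$.

Otherwise let $\ell\ge1$ be minimal with $N_b(x-1)\le2^\ell Q$. The jobs have total size at most $m$ before rounding, so $n_b\le2qm\le2^\lambda Q$ and hence $\ell\le\lambda$. By minimality, $N_b(x-1)>2^{\ell-1}Q\ge2^\ell$. Thus $x$ is active at level $\ell$. The plan $X$ is a union of $2^\ell$ plans from $D_\ell$. Adding up their admissibility conditions (iv) gives
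\[
\Phi_b(X,x)\le\Phi_b(x)+2^\ell\kappa q^3=\Phi_b(x)+2^{\ell-1}Q\le\Phi_b(x)+N_b(x-1).\qedhere
\]
\end{proof}

\subsection{Putting the Steps Together}\label{sec:together}

Lemmas~\ref{lem:usable}, \ref{lem:swap} and~\ref{lem:dp} already give a scheme with running time $2^{O(B)}+n^{O(1)}$. To make it linear in $n$, we run the swaps on few machines only.

\begin{lemma}\label{lem:linear}
Given a usable plan, we can schedule the rounded jobs with makespan at most $T+20\eps$ in time $2^{O(B)}+O(n)$.
\end{lemma}

\begin{proof}
Let $U=T+19\eps\le6$, and let $\mathcal C$ be the set of multisets of classes with total size at most $U$. By Lemma~\ref{lem:configs}, $|\mathcal C|=2^{O(B)}$. Consider the linear program with a variable $y_C\ge0$ for each $C\in\mathcal C$ and two kinds of constraints:
\begin{itemize}
\item $\sum_Cy_C\,C$ is exactly the multiset of rounded jobs;
\item for each type $\tau$, the variables of type $\tau$ sum to the number of configurations of type $\tau$ in the plan.
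\end{itemize}
It is feasible by Lemmas~\ref{lem:usable} and~\ref{lem:swap}. We solve it in time $2^{O(B)}(\log n)^{O(1)}$, and for each $C$ we fill $\lfloor y_C\rfloor$ machines with jobs as prescribed by $C$.

At most $|\mathcal C|$ machines remain, and at most $6B|\mathcal C|$ jobs. For each type $\tau$, the fractional parts of the variables of type $\tau$ sum to the number of remaining machines of this type. Divide these fractional parts evenly among those machines. This is a fractional assignment of the remaining jobs that respects the types and has all loads at most $U$. Hence the remaining instance satisfies $\Lambda(R)\le|R|\,U$ for all $R$. Lemma~\ref{lem:swap} schedules it with makespan at most $U+\eps$ in time $2^{O(B)}$.

For the running time, use $2^{O(B)}(\log n)^{c}\le2^{O(B)}+(\log n)^{2c}=2^{O(B)}+O(n)$ for any constant $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
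The class of a job depends only on $\lceil p_j/\eps^2\rceil$. With a table of size $B^2$, we can sort the jobs into classes in time $O(n)+B^{O(1)}$.

We run Algorithm~\ref{alg:plan} for the multiples $T$ of $\eps$ in $[1,3]$, in increasing order, until it returns a plan. This takes time $2^{O(B)}(\lambda+1)\le2^{O(B)}+O(n)$. The rounded jobs have a schedule of makespan at most $(1+2\eps)\OPT$. By Lemma~\ref{lem:dp} we therefore obtain a usable plan for some $T\le(1+3\eps)\OPT\le3$. Lemma~\ref{lem:linear} turns it into a schedule of makespan at most $(1+23\eps)\OPT$. We then restore the original sizes.

Finally we pass through the machines once, and add small jobs to the current machine as long as its load is at most $1$. If a job were left over, all loads would exceed $1$, although the total size is at most $m$. A machine that receives a small job has load at most $1+\eps\le(1+\eps)\OPT$. This step takes time $O(n)$.
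\end{proof}

\section*{Conclusion}

The makespan of sequential jobs on identical machines can be approximated in time $2^{O(1/\eps)}+O(n)$. Under ETH, every scheme for monotone moldable jobs needs an additional logarithmic factor in the exponent. Monotony suffices for arbitrarily good approximation guarantees, but it does not make moldable jobs as easy as sequential ones.

We have not optimized the constant in the exponent of Theorem~\ref{thm:scheme}, and it is large. We also give no upper bound for general monotone jobs, so we do not know whether Theorem~\ref{thm:lower} is tight. Two further questions are whether ETH excludes time $2^{o(1/\eps)}+n^{O(1)}$ for sequential jobs, and whether the logarithm can be removed for uniformly related machines as well.

\end{document}
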